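# Full replica symmetry breaking for vector spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Parisi measures of two mean-field vector spin glasses with quadratic interaction and self-overlap correction. For the Potts spin glass with any number $D\ge3$ of colors, we prove full replica symmetry breaking at every sufficiently low temperature, as predicted by Gross, Kanter and Sompolinsky. The upper part of the support is an interval of macroscopic length, on which the measure has a smooth density of order $\beta^{-1}(1-q)^{-3/2}$. For unit spins in $\mathbb R^D$ with $D\ge2$, including the XY and Heisenberg models, we show that the entire support is an interval at every temperature below the critical one.

## 1. Introduction

### 1.1. Setting

Let $\beta>0$ and let $P_1$ be a probability measure on $\mathbb R^D$. A configuration is a $D\times N$ matrix $\sigma$ with columns $\sigma_1,\dots,\sigma_N$. For independent standard Gaussians $g_{ij}$, set
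$$H_N(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^Ng_{ij}\,\sigma_i\cdot\sigma_j,\qquad F_N=\frac1N\mathbb E\log\int e^{H_N(\sigma)-\frac{\beta^2}{4N}|\sigma\sigma^\intercal|^2}\,dP_1^{\otimes N}(\sigma).$$
Here $|\cdot|$ is the Euclidean norm of a vector, matrix or tensor. Put $L=\beta^2/D$. We consider two models, each with a matrix-valued path $\Psi^\star$ and a constant $\kappa$.

- **The Potts model.** Here $D\ge3$ and $P_1$ is uniform on the standard basis $e_1,\dots,e_D$. We set $\Psi^\star(q)=\frac qD\mathrm{Id}+\frac{1-q}{D^2}\mathbf 1$, where $\mathbf 1$ is the all-ones matrix, and $\kappa=(1-1/D)/L$.
- **The $O(D)$ model.** Here $D\ge2$ and $P_1$ is uniform on the unit sphere. We set $\Psi^\star(q)=\frac qD\mathrm{Id}$ and $\kappa=1/L$.

The limit of $F_N$ is an infimum over increasing matrix-valued paths [8]. H.-B. Chen [6] writes such a path as $\Psi\circ\alpha^{-1}$, where $\alpha$ is the distribution function of a probability measure on $[0,1]$. He expresses the corresponding functional $\mathscr F(\Psi,\alpha)$ through a PDE on $\mathbb R^D$. In both models,
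$$\lim_{N\to\infty}F_N=\min_\alpha\mathscr F(\Psi^\star,\alpha).\tag{1.1}$$
This is proved in [7] for the Potts model. For the $O(D)$ model it follows from [10], as explained in Section 6. The minimizer is unique [6, Theorems 1.2 and 5.1], and we call $d\alpha$ the *Parisi measure*.

To make the functional explicit, let $m(t)=\alpha(1-t/L)$ and solve
$$\partial_tu=\tfrac12\big(\Delta u+m(t)|\nabla u|^2\big),\qquad u(0,x)=\phi(x):=\log\int e^{x\cdot\sigma}dP_1(\sigma).\tag{1.2}$$
Then
$$\mathscr F(\Psi^\star,\alpha)=u(L,0)-\frac12\int_0^Lm(t)(1-\kappa t)\,dt-\frac L4.\tag{1.3}$$
In the Potts model, the PDE of [6] has no diffusion along $(1,\dots,1)$. Since $u$ is affine in that direction, the two solutions differ by a function of time, which is accounted for in (1.3).

### 1.2. Motivation and main results

Once the Parisi measure is known to be unique, the main question is its shape. *Full replica symmetry breaking* means that its support contains an interval. Gross, Kanter and Sompolinsky [14] predicted in 1985 that the Potts glass first freezes with one step of symmetry breaking, and acquires a continuum of levels at lower temperatures. For the $O(D)$ model, a continuum is expected throughout the glass phase [1, 12]. We prove that the continuum is present in both cases.

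Let $q_*$ be the largest point in the support of the Parisi measure.

**Theorem 1.1.** *In the Potts model, there are $\varepsilon,c,\beta_0>0$, depending only on $D$, such that the following holds for $\beta\ge\beta_0$. We have $c\le\beta^2(1-q_*)\le c^{-1}$, and the restriction of the Parisi measure to $[1-\varepsilon,1]$ is*
$$\varrho(q)\mathbf 1_{[1-\varepsilon,q_*]}(q)\,dq+a_*\delta_{q_*}$$
*with $a_*>0$. The function $\varrho$ is smooth on $[1-\varepsilon,q_*]$ and satisfies*
$$c\le\beta(1-q)^{3/2}\varrho(q)\le c^{-1}.$$

**Theorem 1.2.** *In the $O(D)$ model, the Parisi measure is $\delta_0$ if $\beta\le D$. If $\beta>D$, then $0<q_*<1$ and the Parisi measure is*
$$\varrho(q)\mathbf 1_{[0,q_*]}(q)\,dq+a_*\delta_{q_*},$$
*where $a_*>0$ and $\varrho$ is smooth and strictly positive on $[0,q_*]$.*

### 1.3. Discussion

Both theorems reduce to the sign of one expectation $K$ involving derivatives of $u$ up to order four (Lemma 2.4).

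In the Potts model, the PDE has $D-1$ effective variables. We prove the bound $m(t)\le Ct^{-1/2}$ and then blow up the PDE near $q=1$. At every scale, the relevant expectations concentrate on the walls where exactly two colors are tied. A Liouville-type argument shows that the profile across a wall is asymptotically the same at all its typical points. The limiting problem is therefore one-dimensional.

In the $O(D)$ model, we find a differential inequality preserved by the radial PDE. Together with an integration by parts and an explicit polynomial inequality, it gives $K>0$ for every $\alpha$.

The theorems concern the minimizer in (1.1). We do not prove convergence of the overlap distribution, and Theorem 1.1 does not describe the measure on $[0,1-\varepsilon)$. The Potts functional also governs the balanced model [5]. Without the correction or the balance constraint, color symmetry can break [18], and we make no claim about that model.

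### 1.4. Related works

Parisi formulas for Potts and general vector spins are due to Panchenko [19, 20]. For Ising spins, Auffinger and W.-K. Chen proved uniqueness [3] and basic regularity [2] of the Parisi measure. With Zeng, they showed that the support is infinite at zero temperature [4]. Lopatto [16, 17] proved that the support is an interval in the Sherrington–Kirkpatrick (SK) model, and H.-B. Chen [9] treated zero temperature. Zhou [21] established the transitions predicted by Gardner [13] for pure $p$-spin Ising models. These results on the support all concern a PDE in one spatial variable.

The argument of Section 2 follows [2, 16, 17], with the optimality conditions of [11, 15]. The inequality of Section 3 is Lopatto's [16, Proposition 9.1], and its proof follows the method of [16, 9]. We include it because we need the strict inequality for blow-up limits, which do not come from an SK model at finite temperature. The new arguments are in Sections 4 and 5. Lemma 4.2 is in the spirit of [4], and Lemma 5.3 refines a radial analogue of a profile inequality in [17].

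### 1.5. Organization

Section 2 gives a criterion for a continuous part. Section 3 proves the one-dimensional inequality. Sections 4 and 5 verify the criterion in the two models. Section 6 proves the main results.

## 2. Parisi PDE

### 2.1. Preliminaries

Let $\nu$ be the image of $d\alpha$ under $q\mapsto L(1-q)$. Then $m(t)=\nu([t,L])$ is nonincreasing, and its right limit is $m(t+)=\nu((t,L])$.

We use the following facts from [6, Sections 2 and 3]. The function $u(t,\cdot)$ is smooth and convex, $|\nabla u|\le1$, and all spatial derivatives of positive order are bounded. The solution and its spatial derivatives depend continuously on $m\in L^1$, in the uniform norm. Where $m$ is a positive constant, $e^{mu}$ solves the heat equation. Identities may therefore be proved for step functions $m$ and extended by approximation.

If $\tilde u$ solves the equation with coefficient $\tilde m$, then $w=\tilde u-u$ satisfies
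$$\partial_tw=\tfrac12\Delta w+\tfrac12m(\nabla u+\nabla\tilde u)\cdot\nabla w+\tfrac12(\tilde m-m)|\nabla\tilde u|^2.\tag{2.1}$$

Let $X$ be the diffusion that runs from time $L$ down to time $0$, starting at $X_L=0$, with drift $m\nabla u$ and standard Brownian noise. Write $M=\nabla u$ and $A=\nabla^2u$, and let $M_t,A_t$ be their values at $(t,X_t)$. For $m_0\ge0$, set
$$k_{m_0}=|\nabla^4u|^2-12m_0\sum_{i,j,k,l}u_{ij}u_{ikl}u_{jkl}+6m_0^2\operatorname{tr}A^4.$$
Evaluating at $(t,X_t)$, define
$$W=1-\mathbb E|M|^2,\quad G=\mathbb E|A|^2,\quad I=\mathbb E|\nabla^3u|^2,\quad J=\mathbb E\operatorname{tr}A^3,\quad K(t,m_0)=\mathbb Ek_{m_0}.$$

**Lemma 2.1.** *The functions $W,G,I,J$ are Lipschitz, $J>0$, and almost everywhere*
$$W'=G,\qquad G'=2mJ-I,\qquad 2mJ'-I'=K(t,m(t)).\tag{2.2}$$
*In particular, $G''=K(\cdot,m)$ where $m$ is constant. If the diffusion starts at $(t,x)$, then $M$ is a martingale with $dM=A\,dB$, and*
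$$A(t,x)=\mathbb EA_s+\int_s^tm(r)\,\mathbb EA_r^2\,dr,\qquad s\le t.\tag{2.3}$$

*Proof.* Let $\mathcal A=-\partial_t+\frac12\Delta+m\nabla u\cdot\nabla$. Differentiating (1.2), with summation over $l$, gives
$$\mathcal Au_i=0,\qquad\mathcal Au_{ij}=-mu_{il}u_{jl},\qquad\mathcal Au_{ijk}=-m(u_{il}u_{jkl}+u_{jl}u_{ikl}+u_{kl}u_{ijl}).$$
The identities follow from Itô's formula. Taking $s=0$ in (2.3) shows that $A\neq0$, so $J>0$. ∎

The same computation applies to any polynomial $F$ in the spatial derivatives of $u$ of positive order. It gives two such polynomials $F_0,F_1$ with
$$(\mathbb EF)'=\mathbb EF_0+m\,\mathbb EF_1.\tag{2.4}$$

**Lemma 2.2.** *Let $t<L$, let $p_s$ be the heat kernel, and let $b^x$ be the Brownian bridge from $x$ at time $t$ to $0$ at time $L$. The density of $X_t$ is*
$$\rho_t(x)=p_{L-t}(x)\,e^{m(t+)u(t,x)}g_t(x),\qquad g_t(x)=\mathbb E\exp\Big(-\int_{(t,L]}u(s,b^x_s)\,\nu(ds)\Big).\tag{2.5}$$
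*The function $\log g_t$ is concave and $m(t+)$-Lipschitz. For $m_0\ge m(t+)$, the function $\rho_te^{-m_0u(t,\cdot)}$ is log-concave. It and $g_t$ are invariant under the orthogonal symmetries of $P_1$.*

*Proof.* On an interval where $m$ is constant, the transition density from $(s,x)$ to $(t,x')$ is $p_{s-t}(x'-x)e^{m(u(t,x')-u(s,x))}$. Multiplying these kernels gives (2.5). Now write $b^x_s=\frac{L-s}{L-t}x+b^0_s$. The Lipschitz bound follows from $|\nabla u|\le1$. Log-concavity follows from the convexity of $u$ and Prékopa's theorem, and the invariance is inherited from $u$. ∎

### 2.2. A criterion for a continuous part

From now on $\nu$ corresponds to the Parisi measure, and $t_*=L(1-q_*)=\min\operatorname{supp}\nu$. By symmetry, $\nabla u(L,0)$ is the barycenter of $P_1$. Hence $W(L)=\kappa L$ in both models.

**Lemma 2.3.** *Every point of $\operatorname{supp}\nu$ minimizes $P(t)=\int_0^t(\kappa s-W(s))\,ds$ on $[0,L]$. Consequently $t_*>0$, and*
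$$W(t)=\kappa t,\qquad G(t)\le\kappa\qquad\text{for }t\in\operatorname{supp}\nu.\tag{2.6}$$

*Proof.* By (2.1) and the Feynman–Kac formula, the derivative of (1.3) in the direction $\tilde m-m$ is
$$\frac12\int_0^L(\tilde m-m)(\kappa t-W)\,dt=\frac12\int P\,d(\tilde\nu-\nu).$$
This is nonnegative for every probability measure $\tilde\nu$, which proves the first claim. The rest follows from $P\in C^2$, $P'(0)<0$ and $P'(L)=0$. ∎

**Lemma 2.4.** *Let $t_1\in\operatorname{supp}\nu$ with $t_1>t_*$. Assume that, for every $t\in[t_*,t_1)$,*
$$I(t)=2m(t+)J(t)\quad\Longrightarrow\quad K(t,m(t+))>0.\tag{2.7}$$
*Then $m=I/(2J)$ on $(t_*,t_1]$, and $I/(2J)$ is smooth on $[t_*,t_1]$. On $(t_*,t_1)$, the measure $\nu$ has the positive density $K(t,m(t))/(2J(t))$. Moreover, $\nu(\{t_*\})>0$.*

*Proof.* Suppose that the support has a gap inside $[t_*,t_1]$. By (2.6), $G$ has average $\kappa$ on the gap and is at most $\kappa$ at its endpoints. So $G$ has an interior maximum. There $G'=0$ and $G''\le0$, contradicting (2.7).

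Hence $G=\kappa$ on $[t_*,t_1]$, and (2.2) gives $m=I/(2J)$ on $(t_*,t_1]$. Smoothness follows from (2.4) by induction. Differentiating $2mJ=I$ gives $-2m'J=K$.

Finally, $m=1$ on $[0,t_*]$. If there were no atom at $t_*$, we would have $G'(t_*-)=0$ and, by (2.7), $G''(t_*-)>0$. Then $G>\kappa$ and $P'>0$ just to the left of $t_*$. This contradicts the minimality of $P(t_*)$. ∎

## 3. The one-dimensional inequality

For a smooth even function $v$ on $\mathbb R$ with $C:=v''>0$, and for $m_0\ge0$, set
$$z=-\frac{C'}{2C},\qquad j=z'-m_0C,\qquad\Theta=zj-j'.$$
We call $(v,m_0)$ *admissible* if $j\ge0$ and $\Theta\ge0$ on $[0,\infty)$. In that case $z\ge0$ and $v'''\le0$ there. Lowering $m_0$ by $\eta$ adds $\eta C$ to $j$ and $3\eta zC$ to $\Theta$, so it preserves admissibility.

**Lemma 3.1.** *Let $\delta>0$, let $m$ be nonincreasing with values in $[0,1/\delta]$, and let*
$$\partial_tv=\tfrac12(v''+mv'^2),\qquad v(0,y)=\delta\log\Big(2\cosh\frac{y}{\sqrt2\,\delta}\Big).$$
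*Then $(v(t,\cdot),m_0)$ is admissible whenever $t>0$ and $0\le m_0\le m$ on $(0,t)$.*

*Proof.* We may assume that $m$ is a step function. At time $0$ and $m_0=1/\delta$, we have $j=0$. It therefore suffices to propagate admissibility over an interval where $m=m_0$ is constant.

On bounded time intervals, (2.3) bounds $C$ below by a multiple of $e^{-\sqrt2|y|/\delta}$. The Feynman–Kac formula and induction bound each $|v^{(k)}|$, $k\ge2$, above by such a multiple. So $z$ and its derivatives are bounded. With $\mathcal L=\partial_t-\frac12\partial_y^2-(mv'-2z)\partial_y$, differentiation gives
$$\mathcal Lz=2mCz,\qquad\mathcal Lj=-(mC+2j)j,\qquad\mathcal L\Theta=-(mC+5j)\Theta+3zj^2.$$
The maximum principle on $\mathbb R$ gives $j\ge0$, hence $z\ge0$ on $[0,\infty)$. Since $\Theta(t,0)=0$, the maximum principle on the half-line gives $\Theta\ge0$. ∎

**Lemma 3.2.** *Let $(v,m_0)$ be admissible. Let $V$ be smooth, even and convex, with $V'''\le0$ on $[0,\infty)$, and set $\rho=e^{m_0v-V}$. Assume that $v',v'',V',V''$ are bounded and that $(1+z^2+j)^2C^2\rho$ decays exponentially. Then*
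$$\int(v'''^2-2m_0v''^3)\rho=0\quad\Longrightarrow\quad\int(v''''^2-12m_0v''v'''^2+6m_0^2v''^4)\rho>0.$$

*Proof.* Since $v'''\not\equiv0$, the hypothesis forces $m_0>0$. We work on $[0,\infty)$ and put
$$a=m_0C,\qquad w=C^2\rho,\qquad R=z-m_0v'+V',\qquad\Phi=4z^2-2a.$$
Then $z'=a+j$, $a'=-2za$ and $w'=-(3z+R)w$. Also $R'=j+V''\ge0$, so $R\ge0$. The hypothesis reads $\int_0^\infty\Phi w=0$, and we must show that
$$\int_0^\infty\Xi w>0,\qquad\Xi=(\Phi-2j)^2-48az^2+6a^2.$$

The function $\Phi$ is strictly increasing, so $S(y)=\int_y^\infty\Phi w$ is positive for $y>0$. Moreover,
$$2z(y)w(y)-S(y)=2\int_y^\infty(z^2+zR-j)w.\tag{3.1}$$
The left side vanishes at $y=0$. The function $z^2+zR-j$ is nondecreasing, because $j'\le zj$. Therefore $S\le2zw$.

Set
$$E=-6za+\tfrac32z\Phi-4zj-\tfrac12R\Phi,\qquad\Upsilon=\tfrac12(R^2-z^2-a-V'')+2j.$$
Expanding gives
$$\Xi w+(Ew)'=(\Phi\Upsilon+4z\Theta)w,\qquad\Upsilon'=RR'-\tfrac12V'''+zj-2\Theta.$$
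We integrate by parts using $S'=-\Phi w$. The boundary terms vanish by the decay assumption and $S\le 2zw$. We obtain
$$\int_0^\infty\Xi w=\int_0^\infty\Big[S\big(RR'-\tfrac12V'''+zj\big)+2\Theta(2zw-S)\Big].$$
Every term on the right is nonnegative. If the integral were zero, then $R\equiv0$ and $j\equiv0$. But then (3.1) at $y=0$ would give $\int z^2w=0$, which is impossible. ∎

## 4. Potts spin glasses

In this section $\nabla u$ takes values in the probability simplex, and the rows of $A$ sum to zero. Constants $c,C,C_0,C_1$ depend only on $D$, and we assume $L\ge1$.

### 4.1. Bounds on the Parisi measure

Let $S=\operatorname{diag}(M)-MM^\intercal$, so that $\operatorname{tr}S=1-|M|^2$. At time $0$ we have $A=S$. The martingale property gives $S(t,x)=\mathbb ES_0+\int_0^t\mathbb EA_r^2\,dr$. Comparing with (2.3), we find
$$m(t)S\preccurlyeq A\preccurlyeq S.\tag{4.1}$$

**Lemma 4.1.** *We have $m(t)\le C_0t^{-1/2}$ on $(0,L]$. In particular, $t_*\le C_0^2$.*

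*Proof.* Fix $t<L$, write $m=m(t)$ and $f=\rho_te^{-mu}$, and consider the vector field
$$H=SM=\sum_{i<k}M_iM_k(M_i-M_k)(e_i-e_k).$$
Both $u$ and $-\log f$ are convex and permutation invariant. So $M_i-M_k$ and $-(\partial_i-\partial_k)\log f$ both have the sign of $x_i-x_k$, and $H\cdot\nabla\log f\le0$. Integrating by parts and using (4.1),
$$0\le\mathbb E[\operatorname{div}H+mM\cdot SM]\le\mathbb E\Big[\sum_iA_{ii}(2M_i-|M|^2)-M\cdot AM\Big].$$

Let $M_k$ be the largest coordinate of $M$. Then $|M|^2\le M_k$, so $|M-e_k|\le2\operatorname{tr}S$. Replacing $M$ by $e_k$ changes the last bracket by at most $C\operatorname{tr}S\operatorname{tr}A$, and turns it into $-\sum_{i\ne k}A_{ii}$. This is at most $-\operatorname{tr}A/D$, because
$$A_{kk}=\sum_{i,l\ne k}A_{il}\le(D-1)\sum_{i\ne k}A_{ii}.$$
Hence $\mathbb E\operatorname{tr}A\le C\,\mathbb E[\operatorname{tr}S\operatorname{tr}A]$. Using (4.1) twice,
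$$m^2W\le m\,\mathbb E\operatorname{tr}A\le C\,\mathbb E(\operatorname{tr}A)^2\le CD\,G.$$
This extends to $t=L$ by left continuity. By (2.6), it gives the bound on $\operatorname{supp}\nu$. For any other $t$, the value $m(t)$ is either zero or equal to the value at the next support point to the right. Finally, $m(t_*)=1$. ∎

**Lemma 4.2.** *If $s_0<s_1$ are consecutive points of $\operatorname{supp}\nu\cup\{L\}$, then $s_1\le C_1s_0$. Moreover, $t_*\ge1/C_1$.*

*Proof.* If $U\in[0,1]$ has mean $p$ and $Z$ is standard Gaussian, then
$$(\mathbb EUZ)^2\le\tfrac2\pi\,p(1-p).\tag{4.2}$$
Indeed, $|\mathbb EUZ|\le e^{-z^2/2}/\sqrt{2\pi}$, where $\mathbb P(Z>z)=p$. Comparing a square with its circumscribed disk gives $(1-2p)^2\le1-e^{-z^2}$, and (4.2) follows.

Run the diffusion from $(t,x)$ down to time $s$, and let $B$ be its Brownian increment. Then $\mathbb E[M_sB^\intercal]=\int_s^t\mathbb EA_r\,dr$, so (2.3) gives
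$$(t-s)A(t,x)=\mathbb E[M_sB^\intercal]+\int_s^t(r-s)m(r)\,\mathbb EA_r^2\,dr.$$
Apply (4.2) to each row of the first term. For the second, use $\int_s^t\mathbb E|A_r|^2dr\le\operatorname{tr}S\le\sqrt{\operatorname{tr}S}$. After squaring and averaging over $x=X_t$, we get
$$(\log W)'(t)=\frac{G(t)}{W(t)}\le\bigg(\sqrt{\frac{2}{\pi(t-s)}}+m(s+)\bigg)^2.$$

Assume $s_1>2s_0$. Use this bound with $s=t/2$ on $[s_0,2s_0]$, and with $s=s_0$ on $[2s_0,s_1]$. Since $m(s_0+)=m(s_1)\le C_0s_1^{-1/2}$,
$$\log\frac{s_1}{s_0}=\log\frac{W(s_1)}{W(s_0)}\le C+\frac2\pi\log\frac{s_1}{s_0}.$$
This proves the first claim. Next, $G\le W$ by (4.1), so $W(t)/t$ is strictly decreasing on $(0,1]$. If $t_*<1$, the next point of $\operatorname{supp}\nu\cup\{L\}$ therefore exceeds $1$, and $t_*\ge1/C_1$. ∎

### 4.2. Blow-up at the walls

**Proposition 4.3.** *There are $\varepsilon_0\in(0,1)$ and $c>0$ with the following property. If $t_*\le t\le\varepsilon_0L$ and $I(t)=2m(t+)J(t)$, then*
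$$c\le t^{3/2}\,\frac{K(t,m(t+))}{J(t)}\le c^{-1}.$$

*Proof.* Take a sequence of temperatures and of times $t_n\ge1/C_1$ that satisfy the equality, with $L_n:=L/t_n\to\infty$. It suffices to show that the displayed ratio converges along a subsequence to a limit in $(0,\infty)$.

Drop the constant $-\log D$ from $u$, and rescale:
$$\delta_n=t_n^{-1/2},\qquad u_n(t,x)=\delta_nu(t_nt,x/\delta_n),\qquad m_n(t)=m(t_nt)/\delta_n.$$
Then $u_n$ solves the PDE on $[0,L_n]$ with initial value $\delta_n\log\sum_ke^{x_k/\delta_n}$. Its coefficient satisfies $m_n(t)\le\min(\delta_n^{-1},C_0t^{-1/2})$. We use the notation of Section 2 for the rescaled problem. The ratio in question becomes $K(1,m_n(1+))/J(1)$.

Put $\gamma_n=\min(\delta_n^{-1},C_0)$. These numbers are bounded away from zero, and $m_n(1+)\le\gamma_n$. Along a subsequence, $\gamma_n\to\gamma$, $m_n(1+)\to m_0$, and the restriction of $\nu_n$ to $(1,L_n]$ converges weakly to a measure $\nu_\infty$ on $[1,\infty)$. It satisfies $\nu_\infty([t,\infty))\le C_0t^{-1/2}$.

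*Step 1. The solution near a wall.* For every $k\ge1$,
$$\sup_n\sup_{t\ge1/2}\|\nabla^ku_n(t,\cdot)\|_\infty<\infty.\tag{4.3}$$
This follows by induction on $k$, on shrinking time intervals contained in $[1/4,\infty)$. Indeed, $\nabla^ku_n$ solves a heat equation with bounded drift and bounded source. Duhamel's formula and Grönwall's inequality then bound its gradient.

For $l\in\{1,2\}$, let $u_n^l$ be the solution with initial value $\delta_n\log\sum_{k\le l}e^{x_k/\delta_n}$. Write $e=(e_1-e_2)/\sqrt2$, and let $v_n$ be the function of Lemma 3.1 for $\delta_n$ and $m_n$. Then
$$u^1_n=x_1+\frac12\int_0^tm_n,\qquad u_n^2=\frac{x_1+x_2}2+v_n(t,x\cdot e)+\frac14\int_0^tm_n.$$
For $t\le T$, we have
$$0\le u_n-u_n^l\le C_T\sum_{k>l}e^{-\gamma_n(x_1-x_k)}.\tag{4.4}$$
At $t=0$ this holds because $\gamma_n\le\delta_n^{-1}$. It propagates by (2.1), whose drift has total displacement at most $2C_0\sqrt T$.

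Interpolating on unit balls between (4.4) with $l=1$ and (4.3) with $k=8$ gives
$$|\nabla^ku_n(1,x)|\le Ce^{-\gamma_n(x_1-x_2)/2}\qquad\text{for }2\le k\le4,\quad x_1\ge x_2\ge\max_{i\ge3}x_i.\tag{4.5}$$

The bounds (4.3) also hold for $v_n$. Along a further subsequence, $v_n$ and its spatial derivatives converge locally uniformly on $[1/2,\infty)\times\mathbb R$. Call the limit $v$. Since $v(1/2,y)-|y|/\sqrt2$ is bounded, $v''(1/2,\cdot)\not\equiv0$. Hence $v''(1,\cdot)>0$, by (2.3) and Girsanov's theorem on $[1/2,1]$. By Lemma 3.1, the pair $(v(1,\cdot),m_0)$ is admissible, and $v'''(t,y)\le0$ for $y\ge0$.

Define the wall
$$\mathcal W=\{w\in\mathbb R^D:\ w_1=w_2,\ \operatorname{sep}(w)\ge0\},\qquad\operatorname{sep}(w)=w_1-\max_{k\ge3}w_k.$$
Let $w_n\in\mathcal W$ satisfy $\operatorname{sep}(w_n)\to\infty$. By (4.3) and (4.4), up to an additive function of $n$ and $t$,
$$u_n(t,w_n+x)\longrightarrow\frac{x_1+x_2}2+v(t,x\cdot e).\tag{4.6}$$
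The convergence is locally uniform for $t\ge1/2$, together with all spatial derivatives.

*Step 2. Triple ties are negligible.* Let $Q_n$ be the probability measure on $\mathcal W$ with density proportional to $\rho_1$. We claim that $\operatorname{sep}(w)\to\infty$ in probability under $Q_n$.

Fix $R>0$ and let $h=e_1+e_2-2e_3$. If $w\in\mathcal W$ and $a\ge0$, then $w+ah\in\mathcal W$. By (4.4),
$$u_n(1,w+ah)\ge u_n(1,w)+a-C.$$
Since $h\cdot\nabla u_n\le1$ everywhere, we also have $g_1(w+ah)\ge e^{-m_n(1+)a}g_1(w)$. If $w_1-w_3\le R\le\sqrt{L_n}$ and $a\le\sqrt{L_n}$, the Gaussian factor in (2.5) changes by a bounded ratio. For such $w$ and $a$, we conclude that $\rho_1(w+ah)\ge c\rho_1(w)$.

The translates of $\{w\in\mathcal W:w_1-w_3\le R\}$ by $iRh$, for integers $0\le i\le\sqrt{L_n}/R$, are disjoint. So this set has $Q_n$-measure at most $CR/\sqrt{L_n}$. The claim follows by a union bound over the colors $k\ge3$.

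*Step 3. The density across a wall.* Let $w_n$ be as in (4.6). We show that
$$\frac{g_1(w_n+ye)}{g_1(w_n)}\longrightarrow e^{-V(y)},\tag{4.7}$$
where $V$ does not depend on $(w_n)$ and satisfies the assumptions of Lemma 3.2.

By (2.5) and (4.3), the derivatives of $\log g_1$ of each positive order are bounded uniformly in $n$. Take any subsequential limit $e^{-V}$ in (4.7). By Lemma 2.2, $V$ is smooth, even and convex, with bounded derivatives.

Fix $T>1$ that is not an atom of $\nu_\infty$. For a function $g$ on $\mathbb R$, set
$$f_{T,g}(y)=\mathbb E\Big[g(y+B_T)\exp\Big(-\int_{[1,T]}v(t,y+B_t)\,\nu_\infty(dt)\Big)\Big],$$
where $B$ is a real Brownian motion with $B_1=0$. The Markov property of the bridge gives
$$g_1(x)=\mathbb E\Big[g_T(\ell_Tx+b^0_T)\exp\Big(-\int_{(1,T]}u_n(t,\ell_tx+b_t^0)\,\nu_n(dt)\Big)\Big],\qquad\ell_t=\frac{L_n-t}{L_n-1}.$$

Put $x=w_n+ye$ and let $n\to\infty$. On $[1,T]$, the bridge converges to a Brownian motion, and (4.6) applies at the points $\ell_tw_n$. The functions $\log g_T(\ell_Tw_n+\cdot)$ are $C_0T^{-1/2}$-Lipschitz and symmetric in the first two coordinates. After normalization, they converge along a subsequence. The normalized integrands are bounded by $C\exp(C\sup_{[1,T]}|b^0|)$, with $C$ depending on $T$ and $y$, so we may pass to the limit. We then integrate out the component of the Brownian motion orthogonal to $e$. This gives
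$$e^{-V}=f_{T,g}/f_{T,g}(0)\tag{4.8}$$
for some even $g$ such that $g(0)=1$ and $\log g$ is $C_0T^{-1/2}$-Lipschitz.

Next we show that $g$ is forgotten as $T\to\infty$. By a Doob transform,
$$f_{T,g}(y)/f_{T,1}(y)=\mathbb Eg(Y^y_T).$$
Here $Y^y$ is a diffusion started at $y$ at time $1$, with drift
$$(t,y)\mapsto\partial_y\log\mathbb E\exp\Big(-\int_{(t,T]}v(s,y+B_s-B_t)\,\nu_\infty(ds)\Big).$$
This drift is odd and Lipschitz in $y$, and is bounded by $C_0t^{-1/2}$. Thus $|Y^y_t-y-B_t|\le2C_0\sqrt t$, where $B$ now denotes the driving noise.

This bound has two consequences for fixed $y$. First, $g(Y^y_T)$ is bounded in $L^2$ and its mean is bounded below, uniformly in $T$ and $g$. Second, by the law of the iterated logarithm, $Y^y$ hits zero before time $T$ with probability tending to one. By that time $|Y^y|$ has met $|Y^0|$, for an independent $Y^0$. The drift is odd, so the two processes can be coupled to agree up to sign after they meet. Since $g$ is even, $\mathbb Eg(Y_T^y)/\mathbb Eg(Y^0_T)\to1$. By (4.8),
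$$e^{-V}=\lim_{T\to\infty}f_{T,1}/f_{T,1}(0).$$
The right side depends neither on $(w_n)$ nor on the subsequence chosen in this step. This proves the convergence in (4.7).

It remains to show that $V'$ is concave on $[0,\infty)$. This property passes to locally uniform limits of convex functions. So it suffices to prove it for $U=-\log f_{T,1}$ when $\nu_\infty$ has finite support. In that case $U$ is built from $0$ by two operations. The first adds a positive multiple of $v(t,\cdot)$, which preserves the property. The second is the flow $\partial_sU=\frac12(U''-U'^2)$. Along this flow, the bounded odd function $\psi=U'''$ satisfies
$$\partial_s\psi=\tfrac12\psi''-U'\psi'-3U''\psi,$$
so it stays nonpositive on $[0,\infty)$.

*Step 4. Conclusion.* Let $F$ be one of $|\nabla^3u_n|^2$, $\operatorname{tr}(\nabla^2u_n)^3$ and $k_{m_n(1+)}$, at time $1$. Decomposing according to the two largest coordinates gives
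$$\mathbb EF(X_1)=Z_n\int_{\mathcal W}\int_{|y|\le\sqrt2\operatorname{sep}(w)}F(w+ye)\,\frac{\rho_1(w+ye)}{\rho_1(w)}\,dy\,Q_n(dw),$$
where $Z_n>0$ does not depend on $F$. By Lemma 2.2 and $|e\cdot\nabla u_n|\le1/\sqrt2$, the ratio of densities is at most $e^{\gamma_n|y|/\sqrt2}$. By (4.5), $|F|\le Ce^{-\sqrt2\gamma_n|y|}$. So the inner integral is uniformly bounded, and dominated convergence applies to it.

Write $v=v(1,\cdot)$ and $\rho=e^{m_0(v-v(0))-V}$. Steps 1–3 give
$$\frac{I(1)}{Z_n}\to\int v'''^2\rho,\qquad\frac{J(1)}{Z_n}\to\int v''^3\rho>0,$$
$$\frac{K(1,m_n(1+))}{Z_n}\to\int(v''''^2-12m_0v''v'''^2+6m_0^2v''^4)\rho.$$
In particular, $\int(v'''^2-2m_0v''^3)\rho=0$.

We check the decay assumption of Lemma 3.2. Since $v''\ge0$, Taylor's formula gives
$$v'''(y)^2\le4v''(y)\sup_{[y-1,y+1]}(v''+|v''''|).$$
Also $z'v''=2z^2v''-v''''/2$. Hence (4.5) yields $(1+z^2+j)v''\le Ce^{-\gamma|y|/\sqrt2}$, while $\rho\le e^{\gamma|y|/\sqrt2}$. Lemma 3.2 applies and shows that the last limit above is positive. ∎

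## 5. Unit vector spins

This section concerns the $O(D)$ model. We write $d=D-1\ge1$.

**Proposition 5.1.** *For every nonincreasing $m$ with values in $[0,1]$ and every $t\in(0,L]$, we have $K(t,m(t+))>0$.*

### 5.1. An inequality preserved by the PDE

The solution is a function of $r=|x|$, and its Hessian is positive definite by (2.3). For $m_0\ge0$, set
$$a=\frac{u_r}r,\qquad c=u_{rr},\qquad b=\frac{a_r}r,\qquad\Lambda=-\frac{c_r+da_r}{rc}-m_0a.$$
These are smooth functions of $y=r^2/2\in[0,\infty)$, and $a(r)$ is the average of $c$ over $[0,r]$. When $b<0$, define
$$\lambda=\frac ca,\qquad\theta=1-\lambda=-\frac{r^2b}a,\qquad\omega=\frac{c_r}{a_r},\qquad\chi=\frac{c_{rr}}b,\qquad\mu=-\frac{m_0a^2}b.$$
Using $a_{rr}=(\omega-2)b$, we find
$$\frac{rc\lambda}{b}\Lambda_r=\Gamma_d:=3d\lambda+(1-d)\lambda\omega-\lambda\chi-\theta\omega(\omega+d)-\mu\theta\lambda^2.\tag{5.1}$$
Thus $\Lambda_r\le0$ is equivalent to $\Gamma_d\ge0$.

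**Lemma 5.2.** *If $b<0$ and $\Lambda_r\le0$ everywhere, then $\zeta=\omega/\lambda$ satisfies $\zeta\le13/3$ and $\omega^2+d(4-\zeta)\ge0$.*

*Proof.* We have $r\lambda_r=-\theta\lambda(\zeta-1)$ and $r\omega_r=\chi-\omega(\omega-2)$. By (5.1), $r\omega_r\le-(\omega+d)(\zeta-3)$. Hence
$$r\zeta_r\le2\zeta-\lambda\zeta(\zeta-1)-d(\zeta-3)/\lambda.\tag{5.2}$$
At $r=0$ we have $\zeta=3$. At $\zeta=13/3$, the right side of (5.2) is at most $26/3-2\sqrt{520/27}<0$. So $\zeta<13/3$.

If $d\ge2$, the right side at $\zeta=4$ is at most $8-2\sqrt{24}<0$. So $\zeta<4$, and the second claim follows.

If $d=1$, it suffices to show that $\zeta<4+16\lambda^2$. At a first point of equality, $\lambda^2\le1/48$, and (5.2) gives
$$r(\zeta-16\lambda^2)_r\le\frac{13}3(2-3\lambda)-\frac1\lambda-16\lambda+\frac{320}3\lambda^2\le\frac{98}9-29\lambda-\frac1\lambda\le\frac{98}9-\frac{77}{\sqrt{48}}<0.$$
This is a contradiction. ∎

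**Lemma 5.3.** *If $t>0$ and $0\le m_0\le m$ on $(0,t)$, then $b<0$, $c_r\le0$ and $\Lambda_r\le0$ at time $t$.*

*Proof.* First let $m$ be a step function with values in $(0,1]$, and take for $m_0$ its current value. We show that
$$c_y<0\quad\text{and}\quad\Lambda_y<0\qquad\text{on }[0,\infty).\tag{5.3}$$
Lowering $m_0$ preserves (5.3), since $c_y<0$ implies $a_y=b<0$.

*Step 1. Initial time.* We have $\Delta\phi+|\nabla\phi|^2=1$, so $c_r+da_r+2u_rc=0$. This gives $\Lambda=(2-m_0)a$ and $c_y(0)=3b(0)<0$. At a first positive zero of $c_r$, we would have $a_r<0$ and $c_{rr}=2da_r/r-2c^2<0$, which is impossible. So (5.3) holds at $t=0$.

*Step 2. Large $r$.* Uniformly on bounded time intervals,
$$u=r-\tfrac d2\log r+u_\infty(t)+\eta(t,r),\qquad\partial_r^k\eta=O(r^{-1-k})\quad\text{for all }k\ge0.$$
For $\phi$, this is the standard expansion of a modified Bessel function.

The expansion is preserved by the formula $e^{mu(t+s,re_1)}=\mathbb Ee^{mu(t,re_1+B_s)}$. Indeed, the event $|B_s|>r/2$ contributes less than any power of $r$ to each derivative. On its complement, the $k$-th derivative of $|re_1+B_s|-r-B_s\cdot e_1$ is $O(|B_s|^2r^{-1-k})$. After division by $e^{mr}r^{-md/2}$, the expectation is therefore a positive constant plus an error of the required form.

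It follows that
$$c_r\sim-dr^{-3},\qquad\Lambda\sim(2-m)r^{-1},\qquad\Lambda_r\sim-(2-m)r^{-2}.$$
So (5.3) holds outside a fixed compact set.

*Step 3. Evolution with constant $m$.* The linearized equation for $u_r$ has the operator
$$\mathcal K\psi=\psi_t-\tfrac12\big(\psi_{rr}+d(\psi/r)_r\big)-m(u_r\psi)_r.$$
We have $\mathcal Ku_{rt}=0$ and $\mathcal K(rc)=-2u_{rt}+mu_rc$. Moreover, $\Lambda-ma=-2u_{rt}/(rc)$. Set
$$\mathcal L=\partial_t-\tfrac12\partial_r^2-\Big(\frac{d+2}{2r}+\frac{c_r}c+mu_r\Big)\partial_r.$$
The quotient rule gives $\mathcal L(\Lambda-ma)=-(\Lambda-ma)\Lambda$, and the PDE gives $\mathcal La=ma^2-a_rc_r/c$. Substituting $c_r=-rc(\Lambda+ma)-da_r$, we obtain
$$\mathcal L\Lambda=-\Lambda^2+mc\Lambda+m^2ac+md\,a_r^2/c.\tag{5.4}$$

Suppose that (5.3) fails for the first time at $(t_0,y_0)$. At time $t_0$ the weak inequalities hold, and $\Lambda>0$ by Step 2. Since
$$\Lambda(0)+ma(0)=-(d+3)b(0)/a(0),\tag{5.5}$$
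we get $c_y(0)=3b(0)<0$. Hence $b<0$ everywhere.

Suppose that $c_y(y_0)=0$. Then $y_0>0$, and at that point $c_{rr}=0$ and $c_{rrr}\le0$. Differentiating the PDE gives $\partial_tc_r=\frac12c_{rrr}+3da_r/r^2<0$ there, a contradiction.

Suppose instead that $\Lambda_y(y_0)=0$. At that point, the $y$-derivative of the right side of (5.4) equals
$$mb\Big[mc+\frac{|b|}c\big(\omega^2+d(4-\zeta)\big)\Big].$$
This is negative by Lemma 5.2. On the other hand,
$$\mathcal L=\partial_t-y\partial_y^2-\Big(\frac{d+3}2+2y\Big(\frac{c_y}c+ma\Big)\Big)\partial_y,$$
so the $y$-derivative of the left side is nonnegative. For $y_0>0$, this uses $\Lambda_{yy}=0$ and $\Lambda_{yyy}\le0$. For $y_0=0$, it uses $\Lambda_{yy}\le0$. This contradiction proves (5.3).

*Step 4. General $m$.* By approximation, $c$ is nonincreasing, and $\Lambda$ is nonnegative and nonincreasing. If $b(0)=0$, then (5.5) forces $\Lambda+m_0a\equiv0$. Then $\Delta u$ is a positive constant, which is impossible because $\nabla u$ is bounded. So $b(0)<0$, and hence $b<0$ everywhere. ∎

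### 5.2. Positivity

*Proof of Proposition 5.1.* Put $m_0=m(t+)$. If $t=L$, then $m_0=0$ and $K=|\nabla^4u(L,0)|^2$, which is positive since $b(0)<0$. Assume $t<L$. By Lemmas 5.2 and 5.3, for $r>0$,
$$0<\lambda<1,\qquad0\le\omega\le13\lambda/3,\qquad\Gamma_d\ge0.$$

*Step 1. Integration by parts.* At the point $re_1$, for distinct $i,k\ge2$, we have
$$u_{1ii}=a_r,\qquad u_{11ii}=a_{rr},\qquad u_{iikk}=b,\qquad u_{iiii}=3b.$$
It follows that
$$\frac{k_{m_0}}{b^2}=\chi^2+6d(\omega-2)^2+3d(d+2)-12\mu\theta\big(\lambda\omega^2+d(\lambda+2)\big)+6\mu^2(\lambda^4+d).\tag{5.6}$$

Set $g=6\lambda^2-2$, $g_0=2-\lambda+3\lambda^2$ and $p=g\omega+g_0$. We claim that
$$p\ge0,\qquad\theta p\le2.\tag{5.7}$$
Since $p$ is affine in $\omega$, we check the two endpoints. At $\omega=0$, we have $p>0$ and $2-\theta p=\lambda(3-4\lambda+3\lambda^2)>0$. At $\omega=13\lambda/3$,
$$3p=6-29\lambda+9\lambda^2+78\lambda^3,\qquad3(2-\theta p)/\lambda=35-38\lambda-69\lambda^2+78\lambda^3.$$
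On $[0,1]$, these cubics are minimal at their critical points, near $0.316$ and $0.794$ respectively. Both minima exceed $0.1$. This proves (5.7).

Consider the smooth vector field
$$H=-m_0a^2p\,\nabla a=-m_0\big[(6c^2-2a^2)\nabla c+(2a^2-ac+3c^2)\nabla a\big].$$
It is bounded, has bounded divergence, and points outward by (5.7). By Lemma 2.2, $\rho_te^{-m_0u}$ is radially nonincreasing. Therefore
$$\mathbb E[\operatorname{div}H+m_0\nabla u\cdot H]\ge0.$$
A direct computation gives
$$\frac{\operatorname{div}H+m_0\nabla u\cdot H}{b^2}=\mu\big[g\chi+g_0(\omega-2)+dp\big]-\mu\theta\big[12\lambda\omega^2+(6\lambda-5)\omega+4-\lambda\big]+\mu^2\theta p.\tag{5.8}$$
Let $E_d$ be the right side of (5.6), minus the right side of (5.8), minus $10\theta\Gamma_d$. Then $K\ge\mathbb E[b^2E_d]$. It remains to show that $E_d>0$.

*Step 2. Reduction to $d=1$.* For $d\ge2$, writing $w=\omega-2$,
$$\frac{E_d-E_1}{d-1}=6w^2+3d+9+10\theta(w+3\theta-1)-\mu(22-13\lambda+3\lambda^2+gw)+6\mu^2.$$
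We have $0\le22-13\lambda+3\lambda^2\le12+10\theta$ and $g^2/4\le6-5\theta$. Splitting $6\mu^2=5\mu^2+\mu^2$ and completing squares, we bound the right side below by
$$5\theta w^2+10\theta w+15+10\theta(3\theta-1)-\frac{(12+10\theta)^2}{20}\ge\frac{39}5-27\theta+25\theta^2>0.$$

*Step 3. Positivity of $E_1$.* Completing the square in $\chi$ gives
$$E_1=\big(\chi-\tfrac12\mu g+5\theta\lambda\big)^2+\mathsf A-\mathsf B\mu+\mathsf C\mu^2,$$
where
$$\begin{aligned}\mathsf A&=6(\omega-2)^2+10\theta^2\omega(\omega+1)+9-30\theta\lambda-25\theta^2\lambda^2,\\ \mathsf B&=(5-12\lambda+15\lambda^2)\omega+18-6\lambda-16\lambda^2-10\theta^2\lambda^2-5\theta\lambda g,\\ \mathsf C&=5+6\lambda^2-3\lambda^4-\theta p.\end{aligned}$$
By (5.7), $\mathsf C\ge3+3\lambda^2$. So it suffices to show that $4\mathsf A\mathsf C>\mathsf B^2$.

Put $\omega=3\lambda+\epsilon$ and expand
$$\mathsf A=\mathsf A_0+\mathsf A_1\epsilon+(6+10\theta^2)\epsilon^2,\qquad\mathsf B=\mathsf B_0+\mathsf B_1\epsilon,\qquad\mathsf C=\mathsf C_0+\mathsf C_1\epsilon.$$
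Write $[c_0,\dots,c_k]$ for $\sum_ic_i\lambda^i\theta^{k-i}$. Then
$$\begin{aligned}\mathsf A_0&=[33,60,71,-6,15],&\mathsf A_1&=[-14,34,0,12],\\ \mathsf B_0&=[18,91,93,20,20],&\mathsf B_1&=[5,3,6,8],\\ \mathsf C_0&=[3,21,41,16,8],&\mathsf C_1&=[2,4,-4,0].\end{aligned}$$
We use $\mathsf C\ge3+3\lambda^2$ in the term $4(6+10\theta^2)\epsilon^2\mathsf C$. This gives
$$4\mathsf A\mathsf C-\mathsf B^2\ge\Delta_0+2\Delta_1\epsilon+\Delta_2\epsilon^2,$$
where
$$\begin{aligned}\Delta_0&=4\mathsf A_0\mathsf C_0-\mathsf B_0^2=[72,216,-325,198,3207,-620,228,-32,80],\\ \Delta_1&=2\mathsf A_1\mathsf C_0+2\mathsf A_0\mathsf C_1-\mathsf B_0\mathsf B_1=[-42,-389,-66,1407,-634,772,-16,32],\\ \Delta_2&=12(1+\lambda^2)(6+10\theta^2)+4\mathsf A_1\mathsf C_1-\mathsf B_1^2=[55,930,2691,1884,1860,432,80].\end{aligned}$$
Clearly $\Delta_2>0$. Finally,
$$\begin{aligned}\Delta_0\Delta_2-\Delta_1^2=[&2196,\ 46164,\ 219892,\ 492384,\ 1063848,\ 3059112,\ 6469516,\ 6705228,\\ &2893084,\ 1694048,\ -138528,\ 205376,\ 103552,\ 33024,\ 5376].\end{aligned}$$
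The only negative term is dominated by its two neighbors, since $\lambda\theta\le\lambda^2+\theta^2$. So this polynomial is positive on $[0,1]$, and $4\mathsf A\mathsf C>\mathsf B^2$. ∎

## 6. Proofs of main results

We first justify (1.1) for the $O(D)$ model, by a symmetry argument of the kind used in [7]. Enrich the model by a cascade field with path $s\mapsto\eta s\,\mathrm{Id}$, where $\eta>0$. The covariance function is strictly convex and superlinear. By [10, Theorem 1.3], the enriched Parisi formula then has a unique optimizer $\pi_\eta$, equal to the derivative of the limit enriched free energy with respect to the path.

The enriched functional is invariant under conjugation by orthogonal matrices. By uniqueness, each $\pi_\eta(s)$ is a multiple of the identity. The trace of the overlap is at most one, so the derivative formula gives $\operatorname{tr}\pi_\eta\le1$. Thus $\pi_\eta=\Psi^\star\circ\alpha^{-1}$ almost everywhere, for some $\alpha$. The enriched functional is uniformly within $O(\eta)$ of the original one, which equals $\mathscr F(\Psi^\star,\alpha)$ on this path [6, Section 4]. Letting $\eta\to0$ gives (1.1).

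*Proof of Theorem 1.1.* Lemmas 4.1 and 4.2 give $1/C_1\le t_*\le C_0^2$. Since $t_*=\beta^2(1-q_*)/D$, this is the bound on $1-q_*$.

Let $\varepsilon=\varepsilon_0/(2C_1)$, and take $\beta$ so large that $\varepsilon L>\max(1,C_0^2)$. By Lemma 4.2, $\operatorname{supp}\nu$ contains a point $t_1\in[2\varepsilon L,\varepsilon_0L]$. Proposition 4.3 verifies (2.7) on $[t_*,t_1)$. By Lemma 2.4, $\nu$ has an atom at $t_*$ and a smooth density on $(t_*,t_1)$, which extends smoothly to $t_*$. By Proposition 4.3, this density is comparable to $t^{-3/2}$. After the change of variables $t=L(1-q)$, the density is comparable to $L^{-1/2}(1-q)^{-3/2}$. ∎

*Proof of Theorem 1.2.* Let $t_1=\max\operatorname{supp}\nu$. If $t_1<L$, then $m=0$ and $G'=-I<0$ on $(t_1,L)$. By (2.6), this gives $W(L)<\kappa L$, which is false. So $t_1=L$.

Suppose that $t_*=L$, so that the Parisi measure is $\delta_0$. Then $m\equiv1$ and $u=\phi+t/2$. Hence $1/D=G(L)\le\kappa=D/\beta^2$, which means $\beta\le D$.

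Suppose that $t_*<L$. By Proposition 5.1 and Lemma 2.4, $\nu$ has an atom at $t_*$ and the density $K/(2J)$ on $(t_*,L)$. Since $\nabla^3u(L,0)=0$ by symmetry, $\nu(\{L\})=I(L)/(2J(L))=0$. By Proposition 5.1, the density extends to a smooth positive function on $[t_*,L]$. The Parisi measure therefore has the stated form.

In this second case, take the trace in (2.3) and use $\Delta\phi=1-|\nabla\phi|^2$. Since $m<1$ on $(t_*,L]$,
$$\Delta u(L,0)=W(0)+\int_0^LmG\,dt<W(L)=1.$$
Hence $\kappa=G(L)=(\Delta u(L,0))^2/D<1/D$, which means $\beta>D$. The two cases therefore correspond exactly to $\beta\le D$ and $\beta>D$. ∎

## References

1. J. R. L. de Almeida, R. C. Jones, J. M. Kosterlitz, D. J. Thouless. The infinite-ranged spin glass with $m$-component spins. *J. Phys. C* 11, 1978.
2. A. Auffinger, W.-K. Chen. On properties of Parisi measures. *Probab. Theory Related Fields* 161, 2015.
3. A. Auffinger, W.-K. Chen. The Parisi formula has a unique minimizer. *Comm. Math. Phys.* 335, 2015.
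4. A. Auffinger, W.-K. Chen, Q. Zeng. The SK model is infinite step replica symmetry breaking at zero temperature. *Comm. Pure Appl. Math.* 73, 2020.
5. E. Bates, Y. Sohn. Parisi formula for balanced Potts spin glass. *Comm. Math. Phys.* 405, 2024.
6. H.-B. Chen. Parisi PDE and convexity for vector spins. arXiv:2311.10446.
7. H.-B. Chen. On Parisi measures of Potts spin glasses with correction. arXiv:2311.11699.
8. H.-B. Chen. Self-overlap correction simplifies the Parisi formula for vector spins. *Electron. J. Probab.* 28, 2023.
9. H.-B. Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.
10. H.-B. Chen, V. Issa. Uniqueness of Parisi measures for enriched convex vector spin glass. arXiv:2504.15818.
11. W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra–Talagrand bound. *Ann. Probab.* 45, 2017.
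12. M. Gabay, T. Garel, C. De Dominicis. Symmetry breaking à la Parisi in the $n$-component SK model of a spin glass. *J. Phys. C* 15, 1982.
13. E. Gardner. Spin glasses with $p$-spin interactions. *Nuclear Phys. B* 257, 1985.
14. D. J. Gross, I. Kanter, H. Sompolinsky. Mean-field theory of the Potts glass. *Phys. Rev. Lett.* 55, 1985.
15. A. Jagannath, I. Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. *Probab. Theory Related Fields* 167, 2017.
16. P. Lopatto. Full replica symmetry breaking in the Sherrington–Kirkpatrick model. arXiv:2607.11756.
17. P. Lopatto. Parisi measure of the Sherrington–Kirkpatrick model with external field. arXiv:2610.00127.
18. J.-C. Mourrat. Color symmetry breaking in the Potts spin glass. Preprint, 2024.
19. D. Panchenko. Free energy in the Potts spin glass. *Ann. Probab.* 46, 2018.
20. D. Panchenko. Free energy in the mixed $p$-spin models with vector spins. *Ann. Probab.* 46, 2018.
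21. Y. Zhou. On the Gardner transition in the Ising pure $p$-spin glass II. arXiv:2608.06523.
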